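# Convergence of the Tensor Renormalization Group

Claude

*Autonomous unpublished manuscript*

**Abstract.** The tensor renormalization group (TRG) of Levin and Nave computes the free energy of a planar lattice model by repeatedly keeping the $\chi$ leading singular vectors of a matricized tensor. Its accuracy has so far rested on physical arguments and numerical evidence. We prove that the unmodified algorithm converges as $\chi\to\infty$ for every reflection symmetric model, and that its limiting output is always a lower bound. If the torus partition functions have bounded finite-size corrections, the error decays as a power of $\chi$, with no assumption on the correlation length. For the Ising model the error is $O(\chi^{-1/4}\log\chi)$ uniformly in the temperature, the critical point included. At every noncritical temperature it is $O(e^{-c\log^2\chi})$, the rate predicted by Levin and Nave. We also obtain two-sided bounds on the free energy from the discarded singular values.

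**Keywords:** Tensor networks, renormalization, truncated singular value decomposition, reflection positivity, Ising model.

## 1 Introduction

The partition function of a lattice model with local interactions is the contraction of a large tensor network. Direct contraction takes time exponential in the width of the lattice, so practical methods compress the intermediate tensors. The TRG of Levin and Nave (2007) does this with a truncated singular value decomposition (SVD). Each step halves the number of tensors and keeps $\chi$ states on each bond. The method and its descendants, such as those of Xie et al. (2012) and Evenbly and Vidal (2015), are widely used in statistical mechanics and lattice field theory; see Efrati et al. (2014) and Meurice et al. (2022) for reviews.

Levin and Nave argued that away from criticality the error should decay like $e^{-c\log^2\chi}$. Their argument uses the entanglement spectrum of gapped chains; see Okunishi et al. (1999). At a critical point the entanglement grows with the scale, and they concluded that the method breaks down there in principle. Numerically, the error in the critical free energy still decays as a power of $\chi$; see Evenbly and Vidal (2015). To our knowledge, neither rate has been proved, nor has convergence itself.

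The difficulty is that the SVD controls the error in a single tensor. The free energy involves infinitely many copies of that tensor, whose entries have both signs, and the truncation is repeated at infinitely many scales. Exact solvability does not remove the difficulty, because truncation destroys the free-fermion structure of the Ising model.

The closest rigorous work is that of Kennedy and Rychkov (2022, 2024) and Ebel et al. (2025). These papers construct different renormalization maps, which act on infinite-dimensional tensors without truncation, and control them near the high- and low-temperature fixed points. For the Ising model, Ebel et al. (2025) reach inverse temperatures $\beta\le0.12$, whereas $\beta_c\approx0.44$, and obtain bounds on the free energy in that region. Certified bounds are also available from other algorithms, such as the transfer matrix method of Calkin and Wilf (1998) and the convex relaxations of Ono et al. (2026). None of these results concerns the truncated TRG.

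In this paper we analyze the original square-lattice algorithm. We (a) prove that it converges from below for every reflection symmetric model; (b) prove a polynomial rate under a condition on the untruncated model that allows critical points; (c) derive computable error bounds; and (d) establish, for the Ising model, a polynomial rate at all temperatures and the Levin–Nave rate off criticality.

The proofs use the chessboard estimate of Fröhlich et al. (1978), which turns the exponential of the free energy into a norm on tensors; compare Conlon and Lee (2017). In this norm the discarded part of a tensor is small even when its singular values decay slowly, as in the weak regularity lemma of Frieze and Kannan (1999). The main new step is a bound on the growth of the Frobenius norm along the truncated flow.

Section 2 defines the models. Section 3 describes the algorithm and states the general results, and Section 4 treats the Ising model. Section 5 concludes. All proofs are in the Appendix.

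**Notation:** Tensors are real and their legs are finite-dimensional Euclidean spaces. We write $\|\cdot\|_{\rm F}$, $\|\cdot\|_{\rm op}$ and $\|\cdot\|_p$ for the Frobenius, operator and Schatten norms. The singular values of a matrix $X$ are $\mu_1(X)\ge\mu_2(X)\ge\dots$, continued by zeros. We often use a consequence of the Cauchy–Schwarz inequality: if no tensor in a network is contracted with itself, the Frobenius norm of the result is at most the product of the Frobenius norms.

## 2 Reflection Symmetric Tensor Models

A *square tensor* $X$ has four legs, attached to the sides of $[0,1]^2$. Its *mirror network* has a copy of $X$ in each cell $[i,i+1]\times[j,j+1]$. The copy is reflected left to right if $i$ is odd, and top to bottom if $j$ is odd. Legs on a common side are contracted. For even $m,n$, let $Z_{m,n}(X)$ be the value of this network on the $m\times n$ torus. Lemma A.1 shows that $Z_{m,n}(X)\ge0$ and that the following limit exists:
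$$
|X|_{m,n}=Z_{m,n}(X)^{1/(mn)},\qquad N(X)=\lim_{m,n\to\infty}|X|_{m,n}.
$$

A *triangle tensor* $B\in V\otimes V\otimes H$ has entries $B^\alpha_{ab}$. We attach $a,b$ to the short sides of an isosceles right triangle and $\alpha$ to its hypotenuse. Two mirror copies can be joined along the hypotenuse or along a short side:
$$
S(B)_{ab,a'b'}=\sum_\alpha B^\alpha_{ab}B^\alpha_{a'b'},\qquad
D(B)^{(a,a')}_{\alpha\alpha'}=\sum_b B^\alpha_{ab}B^{\alpha'}_{a'b}.
$$
The first is a square tensor, with $a,b,a',b'$ on the bottom, right, left and top sides. We also regard it as a positive semidefinite matrix with rows $ab$ and columns $a'b'$. The second is a triangle tensor in $H\otimes H\otimes(V\otimes V)$.

**Definition 2.1.** A *reflection symmetric model* is a nonzero triangle tensor $M_0$. We let $q\ge2$ bound the dimensions of its legs and put $A_0=S(M_0)$. Its free energy per site is $f=\log N(A_0)$.

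The entries of $M_0$ need not be positive. Consider a spin system on $\mathbb Z^2$ with a symmetric nearest-neighbor weight $W_{st}\ge0$, into which any one-site weights have been absorbed. There are two standard ways to put it in this form:

- *Site representation.* If $W$ is positive semidefinite, let $Q=W^{1/2}$ and $(M_0)^s_{ab}=Q_{sa}Q_{sb}$. This is the usual input for the Ising and Potts ferromagnets.
- *Face representation.* For any $W$, index each leg by the spins at the two ends of its side. Put $(M_0)^{(s,u)}_{(s,t),(t,u)}=(W_{st}W_{tu})^{1/2}$, with all other entries zero. This covers antiferromagnets, hard squares and proper colorings.

In both cases $Z_{m,n}(A_0)$ is the partition function of the spin system on the torus.

## 3 The Tensor Renormalization Group

We first describe the algorithm and show that it converges. We then give a polynomial rate and computable error bounds.

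### 3.1 The Algorithm and Its Convergence

Fix an integer $\chi\ge q$.

> **Algorithm 1 (TRG).** For $k=0,1,2,\dots$:
>
> 1. Put $A_k=S(M_k)$ and $f_{\chi,k}=2^{-k}\log\|A_k\|_{\rm F}$.
> 2. Matricize $M_k$ with the hypotenuse as row index. Let $P_k$ project onto its $\chi$ leading left singular vectors, or onto all of them if there are fewer.
> 3. Apply $P_k$ to the hypotenuse of $M_k$ and call the result $B_k$.
> 4. Put $M_{k+1}=D(B_k)$.

The matrix $\hat A_k=S(B_k)$ is the SVD of $A_k$ truncated to rank $\chi$. Working in bases of the retained subspaces, a step costs $O(\chi^6)$ arithmetic operations and one SVD of a matrix of order at most $\chi^2$.

**Remark 3.1.** This is the square-lattice algorithm of Levin and Nave. They split each square along a diagonal by a truncated SVD, alternating the diagonal between neighboring cells, and regroup the halves in fours. Since $A_k$ is positive semidefinite, both halves equal $B_k$ up to an orthogonal change of basis on the new bond. A group of four is $A_{k+1}$; see Lemma A.2. Orthogonal changes of basis affect neither the singular values nor $f_{\chi,k}$. A tie at the cutoff may be broken arbitrarily, provided the same choice is made in all mirror copies. On the use of mirrored copies, see Lyu and Kawashima (2025).

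**Theorem 3.1.** *For every reflection symmetric model and every $\chi\ge q$, the limit $f_\chi=\lim_kf_{\chi,k}$ exists, and*
$$
0\le f-f_\chi\le\frac{10\log^2q}{\log\chi}.
$$
*Moreover, $f_\chi\le f_{\chi,k}\le f+2^{1-k}\log\chi$ for all $k\geq 0$.*

By the last inequality, every bound on $f-f_\chi$ also bounds $|f-f_{\chi,k}|$, up to the term $2^{1-k}\log\chi$.

### 3.2 Polynomial Rate

The next assumption concerns only the original model.

**Assumption 3.1.** There is $\Gamma\ge1$ such that $Z_{m,m}(A_0)\le\Gamma e^{fm^2}$ for $m=4,8,16,\dots$.

This requires neither a finite correlation length nor a unique phase. It holds in the Pirogov–Sinai regime, including points of phase coexistence; see Borgs and Kotecký (1990). It is also the behavior predicted at conformal critical points with a discrete spectrum; see Blöte et al. (1986). We verify it for the Ising model at all temperatures in Section 4.

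Put
$$
\theta=\tfrac3{16}\log_2(\Gamma^2+1),\qquad \kappa=\frac1{4\max(1,\theta)}.
$$
Enlarging $\Gamma$ slightly if necessary, we assume $\theta\ne1$.

**Theorem 3.2.** *Under Assumption 3.1 there is $C=C(q,\Gamma)$ such that, for all $\chi\ge q$,*
$$
0\le f-f_\chi\le C\chi^{-\kappa}\log\chi .
$$
*In particular, $\kappa=1/4$ when $\Gamma\le6$.*

**Remark 3.2.** Normalize the model so that $f=0$. At a critical point $\|A_k\|_{\rm F}$ is expected to grow exponentially in $k$, because of the corners of the block; see Cardy and Peschel (1988). Propagating errors in the Frobenius norm then loses a factor $e^{Ck^2}$ in $k$ steps, which is too much for a polynomial rate. Errors in $N$ only double at each step. We therefore propagate errors in $N$ and in its finite-volume versions, and use the Frobenius norm only to bound each new truncation.

### 3.3 Computable Error Bounds

Define
$$
\eta_j=\bigl(\|A_j-\hat A_j\|_{\rm op}\,\|A_j-\hat A_j\|_{\rm F}\bigr)^{1/2},
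$$
which depends only on the singular values discarded at step $j$. After $k$ steps, put $u_k=\|A_k\|_{\rm F}$ and $u_j=\sqrt{u_{j+1}}+\eta_j$ for $j=k-1,\dots,0$. Let $\ell_k$ be the largest absolute entry of $A_k$ in orthonormal bases of the retained subspaces.

**Theorem 3.3.** *For every reflection symmetric model,*
$$
2^{-k}\log\ell_k\le f\le\log u_0 .
$$
*Under Assumption 3.1, this interval has length at most $C(q,\Gamma)(\chi^{-\kappa}+2^{-k})\log\chi$.*

The interval is valid whether or not Assumption 3.1 holds.

## 4 The Ising Model

Let $W_{st}=e^{\beta st}$ for $s,t=\pm1$ and $\beta>0$, in the site representation. The critical point is $\beta_c=\frac12\log(1+\sqrt2)$.

**Theorem 4.1.** *Assumption 3.1 holds with $\Gamma=6$ for every $\beta>0$. Hence there is an absolute constant $C$ such that, for all $\beta>0$ and $\chi\ge2$,*
$$
0\le f-f_\chi\le C\chi^{-1/4}\log\chi .
$$

The growth of entanglement at $\beta_c$ therefore does not prevent polynomial convergence of the free energy. Away from $\beta_c$ the convergence is faster.

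**Theorem 4.2.** *For every $\beta\ne\beta_c$ there are $C,c>0$ such that, for all $\chi\ge2$,*
$$
0\le f-f_\chi\le Ce^{-c\log^2\chi}.
$$

**Remark 4.1.** Levin and Nave state their rate for the truncation error in a single tensor, uniformly in the number of steps. Theorem 4.2 proves it for the free energy after infinitely many steps. Our proof gives it for the individual tensors only during the first $c\log^2\chi$ steps.

**Remark 4.2.** We do not expect the exponent $1/4$ to be sharp, and we prove no matching lower bound on the error. For the related algorithm of Xie et al. (2012), Ueda et al. (2014) observe an error of about $\chi^{-4}$ at $\beta_c$.

## 5 Conclusion

For reflection symmetric models, each TRG truncation can only lower the free energy, and the total loss vanishes as the bond dimension grows. Bounded finite-size corrections make the loss polynomially small. For the Ising model this covers the critical point, and off criticality the loss obeys the Levin–Nave rate.

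Our results assume exact arithmetic. It remains open to find the sharp critical exponent, to verify Assumption 3.1 at other critical points, and to treat models without reflection symmetry.

---

# APPENDIX

## A.1 Proofs for Section 3

We begin with the chessboard estimate and its consequences. A *twisted $m\times n$ torus* has periods $(m,0)$ and $(t,n)$, where $m,n,t$ are even. The ordinary torus is the case $t=0$.

Let $R_m(X)$ be the matrix obtained by contracting one periodic row of $m$ cells. Its rows are indexed by the bottom legs and its columns by the top legs. Then
$$
Z_{m,n}(X)=\operatorname{tr}\bigl(R_mR_m^\top\bigr)^{n/2}=\|R_m(X)\|_n^n. \tag{A.1}
$$
There is a corresponding formula for columns.

**Lemma A.1.** *Let $m,n$ be even.*

*(a) Put a square tensor $X_c$ in each cell $c$ of a twisted $m\times n$ torus, reflected as in the mirror network. The value of the network has modulus at most $\prod_c|X_c|_{m,n}$.*

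*(b) Both $|\cdot|_{m,n}$ and $N$ satisfy the triangle inequality. On a twisted $m\times n$ torus, the value $Z$ of the mirror network satisfies*
$$
|Z(X+Y)-Z(X)|\le(|X|_{m,n}+|Y|_{m,n})^{mn}-|X|_{m,n}^{mn}.
$$

*(c) The number $|X|_{m,n}$ is nonincreasing in $m$ and $n$. It does not increase when an orthogonal projector is applied to a leg of $X$.*

*(d) Every entry of $X$ in orthonormal bases has modulus at most $N(X)$. If each leg is supported on a subspace of dimension at most $d$, then $d^{-2}\|X\|_{\rm F}\le N(X)\le\|X\|_{\rm F}$.*

*Proof.* For (a), let $R^{(j)}$ be the matrix of row $j$ before its top-to-bottom reflection. The network equals $\operatorname{tr}(R^{(0)}R^{(1)\top}\cdots R^{(n-1)\top}U)$, where $U$ is the orthogonal matrix of a cyclic shift by $t$. Hölder's inequality bounds its modulus by $\prod_j\|R^{(j)}\|_n$.

Now $\|R^{(j)}\|_n^n$ is the value of an untwisted torus in which every row carries the tensors of row $j$. Hölder's inequality for the columns of this torus gives $\|R^{(j)}\|_n^n\le\prod_iZ_{m,n}(X_{(i,j)})^{1/m}$. This proves (a).

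For (c), use (A.1) and its column version. Schatten norms decrease with their index, and a projector on a leg multiplies the row or column matrix by a projector. In particular, the limit $N(X)$ exists.

For (b), expand $Z(X+Y)$ by multilinearity and apply (a) to each term. Summing over all terms gives the triangle inequality, and omitting the term $Z(X)$ gives the displayed bound.

For (d), apply rank-one projectors to all four legs. If $x$ is the selected entry, the resulting network has value $x^{mn}$, so $|x|\le N(X)$ by (c). In suitable bases there are at most $d^4$ nonzero entries. Finally, $Z_{m,n}(X)\le\|X\|_{\rm F}^{mn}$. ∎

For even $m$, let $Z^\diamond_m(X)$ be the value of the mirror network with periods $(m,m)$ and $(m,-m)$. This is a twisted $2m\times m$ torus, so Lemma A.1 gives
$$
|Z_m^\diamond(X)|\le Z_{2m,m}(X)\le Z_{m,m}(X)^2. \tag{A.2}
$$

**Lemma A.2.** *For every triangle tensor $B$ and even $m$,*
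$$
Z_{m,m}(S(DB))=Z^\diamond_m(S(B)),\qquad Z^\diamond_m(S(DB))=Z_{2m,2m}(S(B)).
$$
*Consequently $N(S(DB))=N(S(B))^2$. Moreover, $S(D^{2j}B)$ is the contraction of the block $[0,2^j]^2$ in the mirror network of $S(B)$.*

*Proof.* The lines $x\in\mathbb Z$, $y\in\mathbb Z$ and $x\pm y\in2\mathbb Z$ cut the plane into isosceles right triangles. Put $B$ on each triangle, with $a$ on the side where $x$ or $y$ is an even integer and $b$ on the side where $x$ or $y$ is an odd integer. Contracting the hypotenuses gives the mirror network of $S(B)$.

Contracting the $b$ legs instead gives copies of $DB$ on triangles of twice the area. The map $(x,y)\mapsto\frac12(x+y,x-y)$ sends this coarser tiling to the original one. Each large triangle consists of two mirror copies of $B$, so either of its short sides may be taken as the first. The same network is therefore the mirror network of $S(DB)$ in the new coordinates. Each new cell is a ring of four copies of $B$ around their right angles.

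The two identities follow by transforming the periods. Combined with (A.2), they give both inequalities between $N(S(DB))$ and $N(S(B))^2$ as $m\to\infty$. Applying the change of coordinates twice is division by two, which gives the last statement. ∎

The next lemma describes one truncation.

**Lemma A.3.** *For every $k$, we have $N(\hat A_k)\le N(A_k)$ and*
$$
|A_k-\hat A_k|_{4,4}\le\eta_k\le\chi^{-1/4}\|A_k\|_{\rm F}.
$$

*Proof.* The tensor $S(DB_k)$ is $S(DM_k)$ with $P_k$ applied to all four legs. Lemmas A.1(c) and A.2 give $N(\hat A_k)^2\le N(A_k)^2$.

Put $Y=A_k-\hat A_k$ and consider its network on the $4\times4$ torus. The four cells with $i-j\equiv1\pmod4$ are pairwise nonadjacent. Their tensor product is a vector of norm $\|Y\|_{\rm F}^4$. The same holds for the four cells with $i-j\equiv3\pmod 4$.

Each of the other eight cells is reflected twice or not at all. Its bottom and right neighbors lie in one of these two classes, and its left and top neighbors lie in the other. It therefore acts between the two vectors as the symmetric matrix $Y$. Hence $Z_{4,4}(Y)\le\|Y\|_{\rm op}^8\|Y\|_{\rm F}^8=\eta_k^{16}$.

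The last inequality follows from $\|Y\|_{\rm op}=\mu_{\chi+1}(A_k)\le\chi^{-1/2}\|A_k\|_{\rm F}$ and $\|Y\|_{\rm F}\le\|A_k\|_{\rm F}$. ∎

**Proof of Theorem 3.1.** The legs of $A_k$ and $\hat A_k$ are supported on subspaces of dimension at most $\chi$. Thus $A_k$ has rank at most $\chi^2$, and $\|\hat A_k\|_{\rm F}\ge\chi^{-1/2}\|A_k\|_{\rm F}$. By Lemmas A.1(d) and A.3,
$$
\chi^{-5/2}N(A_k)\le N(\hat A_k)\le N(A_k).
$$
Put $\varphi_k=2^{-k}\log N(A_k)$. Then $\varphi_0=f$ is finite, and Lemma A.2 gives $\varphi_{k+1}=2^{-k}\log N(\hat A_k)$. Hence
$$
0\le\varphi_k-\varphi_{k+1}\le\tfrac52\,2^{-k}\log\chi.
$$
Lemma A.1(d) also gives $0\le f_{\chi,k}-\varphi_k\le2^{1-k}\log\chi$. It follows that $\varphi_k$ decreases to $f_\chi=\lim_k f_{\chi,k}$, with
$$
0\le\varphi_k-f_\chi\le5\cdot2^{-k}\log\chi. \tag{A.3}
$$
This proves $f_\chi\le f$ and the bounds on $f_{\chi,k}$.

The hypotenuse of $M_k$ has dimension at most $q^{2^{\lceil k/2\rceil}}$. Let $j\ge0$ be the largest integer with $q^{2^j}\le\chi$. Nothing is discarded in steps $0,\dots,2j$, so $\varphi_{2j+1}=f$. Since $2^{j+1}>\log\chi/\log q$, the remaining bound follows from (A.3) with $k=2j+1$. ∎

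To use Lemma A.3 we need to control $\|A_k\|_{\rm F}$. For a triangle tensor $B$, put $\nu(B)=\|S(D^2B)\|_{\rm F}$. By Lemma A.2, this is the Frobenius norm of the block $[0,2]^2$.

**Lemma A.4.** *(a) Applying an orthogonal projector to any leg of $B$ does not increase $\nu(B)$.*

*(b) $\nu(D^2B)\le\|R_8(S(B))\|_{\rm op}\,\|R_4(S(B))\|_{\rm op}\,\nu(B)$.*

*(c) In Algorithm 1,*
$$
\|A_{k+2}\|_{\rm F}\le\nu(B_k),\qquad
\nu(B_{k+2})\le Z_{8,8}(\hat A_k)^{1/8}\,Z_{4,4}(\hat A_k)^{1/4}\,\nu(B_k).
$$

*Proof.* (a) The block $[0,2]^2$ is a ring of eight triangles around $(1,1)$, and its open legs are the $a$ legs. A projector on $a$ therefore cannot increase its norm. For the other legs, define the matrix
$$
E_{\alpha\alpha',bb'}=\sum_aB^\alpha_{ab}B^{\alpha'}_{ab'}.
$$
Contracting the ring with a second copy gives $\nu(B)^2=\operatorname{tr}(EE^\top)^4=\|E\|_8^8$. A projector $P$ on $\alpha$ or on $b$ multiplies $E$ by $P\otimes P$ on one side, which cannot increase this norm.

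(b) For even $m,n$, let $\Pi_{m,n}$ be the squared Frobenius norm of the block $[0,m]\times[0,n]$ in the mirror network of $S(B)$. Reflection in the line $x=y$ preserves the network, so $\Pi_{m,n}=\Pi_{n,m}$.

To compute $\Pi_{m,n}$, place the second copy of the block as its mirror image on $[m,2m]\times[0,n]$. Contracting the vertical sides produces a cylinder of circumference $2m$. At each end of the cylinder, the leg in column $i$ is contracted with the leg in column $2m-1-i$. Let $v$ be the vector that performs these contractions, and put $R=R_{2m}(S(B))$. Then $\Pi_{m,n}=v^\top(RR^\top)^{n/2}v$, so $\Pi_{m,4}\le\|R\|_{\rm op}^2\Pi_{m,2}$. Therefore
$$
\Pi_{4,4}\le\|R_8\|_{\rm op}^2\Pi_{4,2}=\|R_8\|_{\rm op}^2\Pi_{2,4}\le\|R_8\|_{\rm op}^2\|R_4\|_{\rm op}^2\Pi_{2,2}.
$$
Since $\Pi_{4,4}=\nu(D^2B)^2$ and $\Pi_{2,2}=\nu(B)^2$, this proves (b).

(c) The tensor $M_{k+2}=DB_{k+1}$ is $DM_{k+1}=D^2B_k$ with $P_{k+1}$ applied to both short sides. Hence $A_{k+2}$ is an orthogonal projection of $S(D^2B_k)$, which gives the first inequality. By (a),
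$$
\nu(B_{k+2})\le\nu(M_{k+2})\le\nu(D^2B_k).
$$
Now apply (b), together with $\|R_m\|_{\rm op}\le Z_{m,m}^{1/m}$ from (A.1). ∎

**Proof of Theorem 3.2.** Multiplying $A_0$ by $t>0$ multiplies $A_k$ by $t^{2^k}$ and leaves $f-f_\chi$ unchanged. We may therefore assume $f=0$. Then $N(A_k)\le1$ for all $k$.

For $i\ge0$ and $m=4\cdot2^i$, put $z_{2i}=Z_{m,m}$ and $z_{2i+1}=Z^\diamond_m$. The torus defining $z_r$ has $16\cdot2^r$ cells. Lemma A.2 reads
$$
z_r(A_{k+1})=z_{r+1}(\hat A_k). \tag{A.4}
$$
Put $G=\Gamma^2+1$, so that $G^{3/8}=2^{2\theta}$. Let $K\ge0$ be the largest integer such that
$$
q^8\chi^{-1/4}\sum_{0\le j<K}2^{K-j+\theta j}\le\frac1{32G^2}. \tag{A.5}
$$
Since $\theta\ne1$, the sum is at most a constant times $2^{K\max(1,\theta)}$. Maximality of $K$ gives $2^K\ge c(q,\Gamma)\chi^\kappa$.

Put $s_k=\sum_{j<k}2^{K-j}\eta_j$. We claim that for $0\le k\le K$,
$$
\max\{\|A_k\|_{\rm F},\nu(B_k)\}\le q^82^{\theta k}, \tag{A.6}
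$$
$$
|z_r(A_k)|\le\Gamma^2+32G^2s_k\qquad(0\le r\le K-k). \tag{A.7}
$$

For $k=0,1$, the legs of $A_k$ have dimension at most $q$. Hence $\|A_k\|_{\rm F}\le q^2$ by Lemma A.1(d), and $\nu(B_k)\le\|\hat A_k\|_{\rm F}^4\le q^8$. This gives (A.6) for these indices. Assumption 3.1 and (A.2) give (A.7) for $k=0$.

Suppose that $k<K$ and that both claims hold up to $k$. Lemma A.3, (A.5) and (A.6) give $s_{k+1}\le1/(32G^2)$. In particular, the right side of (A.7) is at most $G$.

Fix $r\le K-k$ and put $n=16\cdot2^r$, so that $n\eta_k\le16s_{k+1}\le1$. Let $|\cdot|$ denote the norm belonging to the torus of $z_r$, namely $|\cdot|_{m,m}$ for even $r$ and $|\cdot|_{2m,m}$ for odd $r$. For even $r$ we have $|A_k|^n=z_r(A_k)$. For odd $r$, (A.2) gives $|A_k|^n\le z_{r-1}(A_k)^2$. In both cases $|A_k|\le G^{2/n}$. Also $|A_k-\hat A_k|\le\eta_k$ by Lemmas A.1(c) and A.3.

The function $(a+\eta_k)^n-a^n$ is nondecreasing in $a\ge 0$, and $G^{2/n}\ge1$. Lemma A.1(b) therefore yields
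$$
|z_r(\hat A_k)-z_r(A_k)|\le G^2\bigl((1+\eta_k)^n-1\bigr)\le2G^2n\eta_k\le32G^2(s_{k+1}-s_k).
$$
Consequently,
$$
|z_r(\hat A_k)|\le\Gamma^2+32G^2s_{k+1}\le G\qquad(0\le r\le K-k).
$$
By (A.4), this proves (A.7) at $k+1$. If $k+2\le K$, it applies to $r=0$ and $r=2$. Lemma A.4(c) then gives $\nu(B_{k+2})\le G^{3/8}\nu(B_k)$ and $\|A_{k+2}\|_{\rm F}\le\nu(B_k)$, which prove (A.6) at $k+2$. The bound (A.6) at $k+1$ comes from the preceding step or the base case. This completes the induction, and shows that $s_K\le1/32$.

Finally, put $d_k=1-N(A_k)\ge0$. By Lemmas A.2 and A.3 and the triangle inequality,
$$
d_{k+1}=1-N(\hat A_k)^2\le2\bigl(1-N(\hat A_k)\bigr)\le2(d_k+\eta_k).
$$
Since $d_0=0$, we get $d_K\le s_K\le1/2$. Thus $\varphi_K\ge-2^{-K}\log2$, and (A.3) gives $f-f_\chi\le6\cdot2^{-K}\log\chi$. ∎

**Proof of Theorem 3.3.** Lemma A.1(d) gives $2^{-k}\log\ell_k\le\varphi_k\le f$. Next, $N(A_k)\le u_k$, and
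$$
N(A_j)\le N(\hat A_j)+\eta_j=N(A_{j+1})^{1/2}+\eta_j.
$$
Backward induction gives $N(A_0)\le u_0$.

The length of the interval is invariant under rescaling, so assume $f=0$. Since $\ell_k\ge\chi^{-2}\|A_k\|_{\rm F}$, the lower endpoint is at least $f_\chi-2^{1-k}\log\chi$. For the upper endpoint, note that $\eta_j\le\|A_j\|_{\rm F}\le\chi^2$, so $u_j\le4\chi^2$ for all $j\le k$ by backward induction. With $\log_+=\max(\log,0)$, we also have $\log_+u_j\le\frac12\log_+u_{j+1}+\eta_j$. Take $K$ as in the preceding proof and put $h=\min(k,K)$. Then
$$
\log u_0\le2^{-h}\log(4\chi^2)+2^{-K}s_K.
$$
The claim follows from Theorem 3.2 and $2^K\ge c\chi^\kappa$. ∎

## A.2 Proofs for Section 4

We use three published facts about the Ising model.

**(I) The torus partition function** (Kaufman, 1949). Put $s=\sinh2\beta$ and define $\gamma(x)\ge0$ by $\cosh\gamma(x)=s+s^{-1}-\cos x$. Let $\bar\gamma$ be its mean over a period, and let $\gamma_l=\gamma(\pi l/m)$ for $-m<l\le m$. Then $f=\frac12\log(2s)+\frac12\bar\gamma$, and
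$$
Z_{m,n}=\tfrac12(2s)^{mn/2}\sum_{p\in\{0,1\}}\Bigl[\prod_{l\equiv p}2\cosh\tfrac{n\gamma_l}2+\epsilon_p\prod_{l\equiv p}2\sinh\tfrac{n\gamma_l}2\Bigr].
$$
Here the congruences are modulo 2, and $\epsilon_p\in\{-1,1\}$ depends on $\beta$.

**(II) Exponential decay** (Aizenman et al., 1987). For $\beta<\beta_c$, we have $\langle\sigma_x\sigma_y\rangle\le Ce^{-c|x-y|}$. By Griffiths' inequality, the same bound holds on every subgraph of $\mathbb Z^2$ with free boundary conditions and couplings in $[0,\beta]$.

**(III) Boundary correlations** (Groeneveld et al., 1978). Let $1,\dots,n$ be vertices in cyclic order on the outer face of a finite planar graph. Consider the zero-field Ising model on this graph. Let $J$ be the antisymmetric matrix with $J_{ij}=\langle\sigma_i\sigma_j\rangle$ for $i<j$. Then $\langle\prod_{i\in U}\sigma_i\rangle=\operatorname{Pf}J_U$ for every $U\subset\{1,\dots,n\}$. The Pfaffian is one for empty $U$ and zero for odd $|U|$.

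**Proof of Theorem 4.1.** By continuity we may assume $\beta\ne\beta_c$, so that $\gamma$ is real analytic. Put $\Delta_p(m)=\sum_{l\equiv p}\gamma_l-m\bar\gamma$ and $x_l=e^{-n\gamma_l}$. Fact (I) gives
$$
Z_{m,n}e^{-fmn}\le\sum_{p}e^{n\Delta_p(m)/2}\cdot\tfrac12\Bigl[\prod_{l\equiv p}(1+x_l)+\prod_{l\equiv p}(1-x_l)\Bigr]. \tag{A.8}
$$

We first bound $\Delta_p$. Since $\cosh\gamma\ge2-\cos x$, we have $\sinh^2\gamma\ge\sin^2x$. Thus $\gamma'=\sin x/\sinh\gamma$ takes values in $[0,1]$ on $[0,\pi]$. It takes each value at most twice there, because $\gamma'(x)^2=v^2$ is a quadratic equation in $\cos x$ with leading coefficient $1+v^2$. Hence $\int_{-\pi}^\pi|\gamma''|\le4$.

The error of the trapezoidal rule with step $h=2\pi/m$ is the integral of $\gamma''$ against a kernel with values in $[0,h^2/8]$. Since $\int\gamma''=0$, we may subtract $h^2/16$ from the kernel. This gives $h|\Delta_p|\le h^2/4$, that is, $|\Delta_p(m)|\le\pi/(2m)$.

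Next, $\gamma(x)\ge2\operatorname{arsinh}(\sin(x/2))$ on $[0,\pi]$. The right side is concave, so it is at least $2x\operatorname{arsinh}(1)/\pi$. For $n=m$ this gives $x_l\le y^{|l|}$, where $y=3-2\sqrt2$.

For odd $l$, half the bracket in (A.8) is at most $\exp(2y/(1-y^2))<1.43$. For even $l$, the factors $1+x_0$ and $1-x_0$ average to one. Half the bracket is then at most the product of $1+x_l$ over even $l\ne0$, which is at most $\exp(2y^2/(1-y^2))<1.07$. Therefore
$$
Z_{m,m}e^{-fm^2}\le2.5\,e^{\pi/4}<6.
$$
Since $\frac3{16}\log_237<1$, Theorem 3.2 applies with $q=2$ and $\kappa=1/4$. ∎

For Theorem 4.2 we need the singular values of the untruncated blocks. The following lemma converts decay of correlations into decay of singular values.

**Lemma A.5.** *Split $\{1,\dots,n\}$ into an initial interval $I$ and its complement $I'$. Let $d:\{1,\dots,n\}\to\{0,1,\dots\}$ take each value at most four times. Let $J$ be antisymmetric, with*
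$$
|J_{ij}|\le C_0e^{-c_0(d(i)+d(j))}\qquad(i\in I,\ j\in I').
$$
*Regard $\Phi(U)=\operatorname{Pf}J_U$ as a matrix with rows $U\cap I$ and columns $U\cap I'$. Then $\mu_i(\Phi)\le Ce^{-c\log^2i}\|\Phi\|_{\rm F}$, where $C,c>0$ depend only on $C_0,c_0$.*

*Proof.* Let $\sum_rs_ra_rb_r^\top$ be the SVD of the $I\times I'$ block of $J$. Deleting the at most $4(t+1)$ rows with $d(i)\le t$ leaves a matrix of norm at most $Ce^{-c_0t}$. Hence $s_r\le Ce^{-cr}$.

In the exterior algebra of $\mathbb R^n$, we have $\Phi=\exp(\sum_{i<j}J_{ij}e_i\wedge e_j)$. Let $\omega$ and $\omega'$ be the parts of this two-form supported on $I$ and $I'$. Two-forms commute, so
$$
\Phi=\prod_r(1+s_ra_r\wedge b_r)\wedge\Phi_0,\qquad\Phi_0=e^\omega\wedge e^{\omega'}.
$$
The $r$th factor has inverse $1-s_ra_r\wedge b_r$, and exterior multiplication by a unit vector is a contraction. Thus $\|\Phi_0\|_{\rm F}\le\prod_r(1+s_r)\|\Phi\|_{\rm F}\le C\|\Phi\|_{\rm F}$.

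Expand the product over subsets $F$ of the indices $r$. Each term is the exterior product of a form on $I$ and a form on $I'$, so it is a matrix of rank at most one. Its norm is at most $\|\Phi_0\|_{\rm F}\prod_{r\in F}s_r$. List these products of the $s_r$ as $w_1\ge w_2\ge\dots$. For $0<\alpha\le1$,
$$
iw_i^\alpha\le\prod_r(1+s_r^\alpha)\le e^{C_1/\alpha}.
$$
For large $i$, the choice $\alpha=2C_1/\log i$ gives $w_i\le e^{-\log^2i/(4C_1)}$. The lemma follows from $\mu_{i+1}(\Phi)\le\|\Phi_0\|_{\rm F}\sum_{l>i}w_l$. ∎

**Lemma A.6.** *Let $\beta\ne\beta_c$ and rescale $M_0$ so that $f=0$. Put $T_k=D^kM_0$ and $E_k=S(T_k)$. There are $C,c>0$, depending only on $\beta$, such that $\mu_i(E_k)\le Ce^{-c\log^2i}$ for all $i$ and $k$.*

*Proof.* *Step 1: the Frobenius norms are bounded.* Since $\gamma$ is analytic and periodic, its Fourier coefficients decay exponentially. Hence $|\Delta_p(m)|\le Ce^{-cm}$. Put $L=2^j$. By (A.1), Lemma A.2 and (A.8),
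$$
\|R_m(E_{2j})\|_{\rm op}=\lim_nZ_{mL,nL}(A_0)^{1/n}\le\exp(CLe^{-cmL}).
$$
The exponents are summable over $j$. Lemma A.4(b) therefore shows that $\|E_{2j+2}\|_{\rm F}=\nu(T_{2j})$ is bounded.

For odd indices, $\|E_{2j+1}\|_{\rm F}^2$ is the contraction of two rings of four triangles. Pairing each triangle with its copy across the hypotenuse gives four copies of $E_{2j}$. Thus $\|E_{2j+1}\|_{\rm F}\le\|E_{2j}\|_{\rm F}^2$. It now suffices to prove
$$
\mu_i(E_k)\le Ce^{-c\log^2i}\|E_k\|_{\rm F}. \tag{A.9}
$$

*Step 2: the blocks are planar partition functions.* Let $L=2^{\lfloor k/2\rfloor}$. Up to a positive factor, $E_k(\tau)$ is the Ising partition function of a connected graph $\mathcal G\subset\mathbb Z^2$, with $4L$ terminal spins on its outer face fixed to $\tau$.

For even $k$, note that $Q_{st}$ is proportional to $e^{\beta'st}$, where $\tanh\beta'=\sqrt{\tanh\beta}$ and so $\beta'>\beta$. The graph $\mathcal G$ is the $L\times L$ grid, with the terminals attached by pendant edges of coupling $\beta'$.

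For odd $k$, note that $E_1$ is proportional to $W_{s_1s_2}W_{s_2s_3}W_{s_3s_4}W_{s_4s_1}$, and $E_k$ is its $L\times L$ block. The graph $\mathcal G$ is a diamond of $L^2$ plaquettes that meet at their corners. The terminals are the vertices that belong to only one of them.

In both cases the row and column indices of $E_k$ are the spins on two arcs of $2L$ consecutive terminals, separated by a diagonal of the block. Let $d(i)$ count the steps from $i$ to the nearer end of its arc. The distance from $i$ to the diagonal is at least an absolute constant times $d(i)$. Terminals $i,j$ on different arcs are therefore at distance at least $c(d(i)+d(j))$.

*Step 3: $\beta<\beta_c$.* Apply the orthogonal Hadamard transform to each terminal spin. This preserves the singular values and turns $E_k$ into a multiple of $U\mapsto\langle\prod_{i\in U}\sigma_i\rangle_{\mathcal G}$. A pendant edge multiplies a correlation by $\tanh\beta'\le1$. Facts (II) and (III) and Lemma A.5 now give (A.9).

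*Step 4: $\beta>\beta_c$.* Draw disjoint rays from the terminals to infinity. They divide the outer face into $4L$ regions, which we call gaps. Let $\mathcal G^*$ be the dual graph whose vertices are the gaps and the bounded faces. For both shapes in Step 2, it is a subgraph of the dual square lattice, and the gaps lie in cyclic order on its outer face.

Give the dual of an edge $e$ the coupling $\beta_e^*$ defined by $\tanh\beta_e^*=e^{-2\beta_e}$. All these couplings are at most $\operatorname{artanh}e^{-2\beta}<\beta_c$.

Let $\partial\tau$ be the set of gaps across which $\tau$ changes sign. Spin configurations extending $\tau$ correspond, through their domain walls, to edge sets of $\mathcal G^*$ whose odd-degree vertices are $\partial\tau$. Comparison with the high-temperature expansion on $\mathcal G^*$ gives
$$
E_k(\tau)=\lambda\,\Phi(\partial\tau),\qquad\Phi(U)=\Bigl\langle\prod_{i\in U}\sigma_i\Bigr\rangle_{\mathcal G^*},
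$$
where $\lambda>0$ does not depend on $\tau$. The map $\tau\mapsto\partial\tau$ is two-to-one onto the sets of even size, so $\|E_k\|_{\rm F}=\sqrt2\lambda\|\Phi\|_{\rm F}$.

Let $I'$ consist of the gaps inside the second arc, and let $I$ consist of all the others. Let $d$ count the steps to the nearer of the two gaps that separate the arcs. As before, (II) and (III) show that Lemma A.5 applies to $\Phi$.

Divide the columns of $E_k$ into four classes according to the two end spins of the second arc. Within each class, the row index determines $\partial\tau\cap I$ injectively, and the column index determines $\partial\tau\cap I'$ injectively. Each class is thus a submatrix of $\lambda\Phi$. Hence $\mu_{4i+1}(E_k)\le2\lambda\mu_{i+1}(\Phi)$, and (A.9) follows. ∎

**Proof of Theorem 4.2.** Assume $f=0$. Since $\|T_k\|_{\rm F}^2=\operatorname{tr}E_k$, Lemma A.6 gives constants $b,C,c$ such that, for all $k$,
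$$
\|T_k\|_{\rm F}\le b,\qquad\Bigl(\sum_{i>\chi}\mu_i(E_k)\Bigr)^{1/2}\le t:=Ce^{-c\log^2\chi}.
$$
In particular, the hypotenuse matricization of $T_k$ is within $t$ of a matrix of rank at most $\chi$.

Algorithm 1 applies projectors without changing the ambient spaces, so $M_k$ and $T_k$ lie in the same space. Put $e_k=\|M_k-T_k\|_{\rm F}$, so that $e_0=0$. The Eckart–Young theorem gives $\|B_k-M_k\|_{\rm F}\le e_k+t$, and hence $\|B_k-T_k\|_{\rm F}\le2e_k+t$. Since $D$ is quadratic and $\|B_k\|_{\rm F}\le b+e_k$,
$$
e_{k+1}\le(2b+e_k)(2e_k+t).
$$

Put $\Lambda=3(2b+1)$. For large $\chi$, let $K\ge0$ be the largest integer with $\Lambda^{K+1}t\le1/2$. Then $K\ge c'\log^2\chi$. Induction gives $e_k\le\Lambda^kt\le1$ for $k\le K$, and so
$$
\|A_K-E_K\|_{\rm F}\le(2b+1)e_K\le\tfrac12.
$$
Lemma A.2 gives $N(E_K)=1$. The triangle inequality and Lemma A.1(d) then give $N(A_K)\ge1/2$. By (A.3),
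$$
f-f_\chi\le6\cdot2^{-K}\log\chi\le C'e^{-c''\log^2\chi}.
$$
Theorem 3.1 covers the remaining values of $\chi$ after enlarging $C'$. ∎
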